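\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{A sharp gap theorem for lengths of geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p,q$ be points of a closed Riemannian $n$-manifold of diameter $d$. We prove that the lengths of the geodesics from $p$ to $q$ leave no gap longer than $2nd$. In particular there are $k$ such geodesics of length at most $2nkd$. This gives a quantitative version of Serre's theorem which is linear in $k$ and free of curvature assumptions, in place of the quadratic bound of Nabutovsky and Rotman.

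The theorem holds for reversible Finsler metrics, and with the largest distance from $q$ in place of $d$. In this form we show that the constant $2n$ is optimal. For Riemannian metrics it is optimal up to a factor $\sqrt2$. Our examples include a Riemannian $n$-sphere on which every closed geodesic is longer than $nd/\sqrt2$.
\end{abstract}

\maketitle
\parskip=4pt

\section{Introduction}\label{sec:intro}

Morse theory converts the homology of loop spaces into geodesics, and the length filtration records how long these geodesics are. The products of string topology interact with this filtration through inequalities for critical levels~\cite{GH}, and the Poincar\'e duality of Cieliebak, Hingston and Oancea~\cite[\S2]{CHO} explains why such inequalities come in pairs. The existence problem behind that work has recently advanced a great deal: the preprints~\cite{OpenAI,CDZ} obtain infinitely many closed geodesics for every Riemannian metric on a simply connected compact symmetric space of rank one. Much less is known about the lengths of the geodesics that topology forces to exist. This paper addresses that question for Serre's theorem~\cite{Serre}, according to which any two points of a closed Riemannian manifold are joined by infinitely many geodesics.

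{\bf Questions about lengths of geodesics. }
Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$ and diameter $d$. Schwarz~\cite{Schwarz} showed that any two points are joined by $k$ geodesics of length at most $Ck$, where $C$ depends on the metric. The source of this linear growth is the inequality $\Cr(X^k)\le k\Cr(X)$ for the critical levels of the Pontrjagin powers of a class $X$. However, critical levels admit no bound in terms of the diameter, even on the $2$-sphere~\cite{FK,Liokumovich}. Nabutovsky and Rotman~\cite{NR-GAFA} nevertheless proved that there are always $k$ geodesics of length at most
$$
   4nk^2d.
$$
Their work leads to the following questions.

(a) Is there a bound of the form $C(n)kd$? This is known for surfaces, where Nabutovsky and Rotman~\cite{NR-sphere} obtained $22kd$ and Cheng~\cite{Cheng} obtained $8kd$. In higher dimensions a linear bound is known with a constant that depends on bounds for curvature, volume and diameter~\cite{BCRS}.

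(b) Must the constant depend on the dimension? The round spheres suggest that it need not. The question arises already for the shortest geodesic loop at a given point, whose length is at most $2nd$ by a theorem of Rotman~\cite{Rotman}.

(c) How long can the shortest closed geodesic be in terms of $d$? This is the diameter version of a question of Gromov~\cite{Gromov}. Balacheff, Croke and Katz~\cite{BCK} found $2$-spheres on which it is slightly longer than $2d$. We know of no earlier example that rules out a bound $Cd$ with $C$ independent of the dimension.

We approach (a) by looking at the gaps between lengths, without trying to follow any particular homology class.

{\bf The gap theorem. }
From now on $M$ is a closed connected manifold of dimension $n\ge2$ with a smooth reversible Finsler metric, for example a Riemannian one. For $q\in M$ we set
$$
   \rho(q)=\max_{x\in M}\dist(q,x),\qquad\text{so that}\quad d/2\le\rho(q)\le d.
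$$
Let $A\subset M$ be a nonempty closed submanifold of dimension less than $n$. The main case is a single point $A=\{p\}$. We denote by $\cS(A,q)\subset[0,\infty)$ the set of lengths of the geodesics that leave $A$ orthogonally and end at $q$.\footnote{In the Finsler case, orthogonality means that the Legendre transform of the initial velocity annihilates $TA$. If $q\in A$, the constant path counts as a geodesic.}

\begin{theorem}[Gap theorem]\label{thm:gap}
For every $t\ge\dist(A,q)$, the interval
$$
   \bigl(t,\;t+2n\rho(q)\bigr]
$$
contains an element of $\cS(A,q)$.
\end{theorem}

There is no assumption on curvature, on the fundamental group, or on nondegeneracy. The case $A=\{q\}$ and $t=0$ gives Rotman's bound $2nd$.

\begin{theorem}[Linear bound in Serre's theorem]\label{thm:linear}
For all $p,q\in M$ and $k\ge1$ there exist $k$ geodesics from $p$ to $q$ whose lengths are pairwise distinct and at most
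$$
   \dist(p,q)+2n(k-1)\rho(q)<2nkd.
$$
\end{theorem}

{\bf Optimality. }
The proof of Theorem~\ref{thm:gap} spends the amount $2\rho(q)$ once for each dimension of $M$. This loss reflects the geometry and cannot be avoided.

\begin{theorem}[Spheres without short loops]\label{thm:examples}
Let $n\ge2$.

(i) For every $c<2n$ there exist a reversible Finsler metric on $S^n$ and a point $q$ such that all nonconstant geodesic loops at $q$, and all nonconstant closed geodesics, are longer than $c\,\rho(q)$.

(ii) For every $c<\sqrt{2n(n+1)}$, in particular for $c=\sqrt2\,n$, the metric can be chosen Riemannian.
\end{theorem}

Thus the constant $2n$ in Theorem~\ref{thm:gap} is the best possible in every dimension.

{\bf Answers to the questions. }
Question (a) is answered affirmatively by Theorem~\ref{thm:linear}. For surfaces the resulting bound $4kd$ also improves the known constant.

Question (b) is answered by Theorem~\ref{thm:examples}: the dependence on $n$ is necessary. The best constant $C(n)$ for Riemannian manifolds lies between $n/\sqrt8$ and $2n$ (Corollary~\ref{cor:constant}).

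Question (c) receives a partial answer. Any bound of the form $c(n)d$ for the shortest closed geodesic must have $c(n)>n/\sqrt2$ (Corollary~\ref{cor:closed}). We do not decide whether such a bound exists in a fixed dimension $n\ge3$. Nor do we determine the exact constant in Theorem~\ref{thm:gap} within the class of Riemannian metrics.

{\bf Structure of the paper and relation to other work. }
In \S\ref{sec:applications} we state a homological form of the gap theorem and derive the applications. It is proved in \S\ref{sec:proof}. Theorem~\ref{thm:examples} is proved in \S\ref{sec:spheres}, independently of the preceding sections. Appendix~\ref{app:energy} recalls how the length and energy filtrations are compared.

The argument in \S\ref{sec:proof} is a filtered version of Serre's own. If the homology of the based loop space had a top degree, then its top class and the fundamental class of $M$ would together give a nonzero class in the contractible path space. We show that a long gap allows the same reasoning to be applied to a sublevel set, whose homology does have a top degree. The device of extending over skeleta at a fixed cost per dimension goes back to Gromov~\cite{Gromov} and is central in~\cite{Rotman,NR-GAFA}. A homological variant for sheaves is used by Guillermou and Vichery~\cite{GV}.

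The examples in \S\ref{sec:spheres} are smoothed billiard tables whose boundary has been shrunk to a point. Replacing a billiard wall by a potential is a standard method~\cite{BG}, and so is the use of the balance of momentum to constrain closed billiard trajectories~\cite{BB}. For Euclidean domains, Irie~\cite{Irie} bounded the shortest periodic billiard trajectory from above in terms of the inradius.

\section{Applications to lengths of geodesics}\label{sec:applications}

\subsection{Length filtration}\label{sec:filtration}

Homology is taken with coefficients in $\Z/2$ unless a local system is indicated. Let $P$ be the space of paths $\gamma:[0,1]\to M$ of Sobolev class $H^1$ with $\gamma(0)\in A$. We write $L:P\to\R$ for the length and $\ev(\gamma)=\gamma(1)$ for the endpoint, and we set
$$
   \Om=\ev^{-1}(q),\qquad \Om^{<s}=\{\gamma\in\Om\mid L(\gamma)<s\}.
$$
We call an interval $[a,b]$ a \emph{homological gap} if $H_*(\Om^{<a})$ has finite total dimension and the inclusion induces an isomorphism
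$$
   H_*(\Om^{<a})\stackrel{\cong}{\longrightarrow}H_*(\Om^{<s})\qquad\text{for all }s\in[a,b].
$$
The only input we need from Morse theory is the following standard fact, see Appendix~\ref{app:energy}.

\begin{lemma}\label{lem:morse}
The set $\cS(A,q)$ is closed, and every interval $[a,b]\subset(0,\infty)$ disjoint from it is a homological gap.
\end{lemma}

\begin{theorem}[Homological gap theorem]\label{thm:hom-gap}
If $[a,b]$ is a homological gap and $a>\dist(A,q)$, then $b-a\le2n\rho(q)$.
\end{theorem}

The proof is given in \S\ref{sec:proof}.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Suppose that $(t,t+2n\rho(q)]$ is disjoint from $\cS(A,q)$. Since this set is closed, it is also disjoint from $[t+\delta,\,t+2n\rho(q)+2\delta]$ for some $\delta>0$. This contradicts Lemma~\ref{lem:morse} and Theorem~\ref{thm:hom-gap}.
\end{proof}

\subsection{Geodesics between two points}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
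Take one minimal geodesic, and apply Theorem~\ref{thm:gap} with $A=\{p\}$ and $t=\dist(p,q)+2ni\rho(q)$ for $i=0,\dots,k-2$. The resulting intervals are pairwise disjoint and do not contain $\dist(p,q)$.
\end{proof}

The same proof gives $k$ geodesics of length less than $2nkd$ from $q$ that meet a given submanifold $A$ orthogonally.

\begin{corollary}\label{cor:constant}
Let $C(n)$ be the infimum of the numbers $C$ with the following property: for all $k$, any two points of any closed connected Riemannian $n$-manifold are joined by $k$ geodesics of length at most $Ckd$. Then
$$
   n/\sqrt8\le C(n)\le2n.
$$
The same holds if only pairs of distinct points are considered.
\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{thm:linear}. For the lower bound, take the metric from Theorem~\ref{thm:examples}(ii) with $c=\sqrt2\,n$. Since $\rho(q)\ge d/2$, the only geodesic from $q$ to $q$ of length at most $nd/\sqrt2$ is the constant one. By compactness, the lengths of the geodesics from $p$ to $q$ of length at most $nd/\sqrt2$ tend to zero as $p\to q$. So for $p$ close to $q$ there is only one such geodesic. Now take $k=2$.
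\end{proof}

\subsection{Closed geodesics}

The inequality $\rho(q)\ge d/2$ and Theorem~\ref{thm:examples}(ii) also give

\begin{corollary}\label{cor:closed}
For every $n\ge2$ there is a Riemannian metric on $S^n$ whose nonconstant closed geodesics all have length greater than $nd/\sqrt2$. \qed
\end{corollary}

\section{Proof of the homological gap theorem}\label{sec:proof}

We abbreviate $\rho=\rho(q)$. Throughout this section we suppose, for a contradiction, that $[a,b]$ is a homological gap with $a>\dist(A,q)$ and $b>a+2n\rho$. The space $\Om^{<a}$ is nonempty, so there is a largest integer $j\ge0$ for which
$$
   V=H_j(\Om^{<a})
$$
is nonzero. For $s\in[a,b]$ we identify $H_j(\Om^{<s})$ with $V$, and we have $H_i(\Om^{<s})=0$ for $i>j$.

Fix $\eps>0$ such that $3\eps$ is smaller than the injectivity radius and
\begin{equation}\label{eq:budget}
   a+nr+2\eps\le b,\qquad\text{where}\quad r=2\rho+3\eps.
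\end{equation}
Choose a triangulation of $M$ whose closed simplices have diameter less than $\eps$, such that $q$ lies in the interior of an $n$-simplex $\sigma_0$. For every vertex $v$ choose a minimal geodesic $\alpha_v$ from $q$ to $v$.

For nearby points $x,y$ we denote by $[x,y]$ the unique minimal geodesic from $x$ to $y$. Thus $\alpha_v=[q,v]$ for the vertices of $\sigma_0$. Concatenation is written from left to right, and $\ol\gamma$ is the reverse of $\gamma$. We suppress reparametrization homotopies, since they change neither lengths nor endpoints.

\subsection{A filtration of the path space}

We extend the length filtration from $\Om$ to $P$ by means of the function
$$
   \lambda(\gamma)=L(\gamma)-\dist(q,\gamma(1)).
$$
Set $P^s=\{\lambda<s\}$, and $P^s_\sigma=P^s\cap\ev^{-1}(\sigma)$ for a simplex $\sigma$. Appending to $\gamma\in\Om$ a minimal geodesic that starts at $q$ does not change $\lambda$.

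\begin{lemma}\label{lem:retract}
For $s>0$ the space $P^s$ deformation retracts onto the set $A$ of constant paths. Its homology with any local coefficients therefore vanishes in degrees $\ge n$.
\end{lemma}

\begin{proof}
Shrink each path to its initial point through its initial segments. By the triangle inequality,
$$
   L(\gamma)-L(\gamma|_{[0,u]})\ge\dist(\gamma(u),\gamma(1))\ge\dist(q,\gamma(1))-\dist(q,\gamma(u)),
$$
so $\lambda$ does not increase. The constant paths have $\lambda\le0$, and $\dim A<n$.
\end{proof}

The map $\ev:P^s\to M$ need not be a fibration. The next lemma is a substitute for local triviality, valid after raising the level by $r$. For a simplex $\sigma$ with a chosen vertex $v$, define
$$
   f:P^s_\sigma\to\Om^{<s+r-2\eps},\qquad f(\gamma)=\gamma\,[x,v]\,\ol{\alpha_v},\quad x=\gamma(1).
$$
This is well defined because $L(\gamma)<s+\rho$ and $L([x,v]\,\ol{\alpha_v})\le\rho+\eps$.

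\begin{lemma}\label{lem:transport}
Every class in the kernel of $f_*$ maps to zero in $H_*(P^{s+r}_\sigma)$. In particular, if $a\le s\le b-r$, then the map $H_i(P^s_\sigma)\to H_i(P^{s+r}_\sigma)$ vanishes for $i>j$.
\end{lemma}

\begin{proof}
For $x\in\sigma$ we have $L(\alpha_v[v,x])\le\dist(q,x)+2\eps$. So there is a map
$$
   g:\sigma\times\Om^{<s+r-2\eps}\to P^{s+r}_\sigma,\qquad g(x,\om)=\om\,\alpha_v[v,x].
$$
The composition $g\circ(\ev,f)$ appends to $\gamma$ a path followed by its reverse. Withdrawing this detour is a homotopy in $P^{s+r}_\sigma$ to the inclusion of $P^s_\sigma$. Since $\sigma$ is contractible, $(\ev,f)_*$ and $f_*$ have the same kernel. This proves the first assertion. In the situation of the second one, the target of $f_*$ vanishes in degree $i$.
\end{proof}

\subsection{The local system of a gap}

Let $\om$ be a loop at $q$ with $L(\om)\le b-a$. Appending $\om$ maps $\Om^{<a}$ to $\Om^{<b}$, so it induces an endomorphism $z\mapsto z\cdot\om$ of $V$. This endomorphism does not change under homotopies through based loops of length at most $b-a$, and it is the identity for the constant loop. Moreover,
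\begin{equation}\label{eq:action}
   (z\cdot\om)\cdot\om'=z\cdot(\om\om')\qquad\text{if}\quad L(\om)+L(\om')\le b-a.
\end{equation}
Indeed, let $\wt z$ and $\wt z'$ be cycles in $\Om^{<a}$ representing $z$ and $z\cdot\om$. By the gap condition, $\wt z'$ is homologous to $\wt z\om$ already in $\Om^{<a+L(\om)}$. Hence $\wt z'\om'$ is homologous to $\wt z\om\om'$ in $\Om^{<b}$.

For vertices $v,v'$ of a common simplex we set
$$
   \om_{vv'}=\alpha_v[v,v']\,\ol{\alpha_{v'}},\qquad T_{vv'}(z)=z\cdot\om_{vv'}.
$$
Each of these loops has length at most $2\rho+\eps$.

\begin{lemma}\label{lem:cocycle}
For vertices $v,v',v''$ of a common simplex we have
$$
   T_{vv}=\id,\qquad T_{v'v''}\circ T_{vv'}=T_{vv''}.
$$
If $v,v'\in\sigma_0$, then $T_{vv'}=\id$.
\end{lemma}

\begin{proof}
The loop $\om_{vv}$ contracts without increase of length. Since $n\ge2$, inequality~\eqref{eq:budget} gives $4\rho+2\eps\le b-a$, so~\eqref{eq:action} applies to $\om_{vv'}\om_{v'v''}$. This loop is homotopic to $\om_{vv''}$ without increase of length: withdraw the detour $\ol{\alpha_{v'}}\alpha_{v'}$, and then deform $[v,v'][v',v'']$ through the paths $[v,x][x,v'']$ with $x\in[v',v'']$. For $v,v'\in\sigma_0$, the loop $[q,v][v,v'][v',q]$ contracts in the same way.
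\end{proof}

The maps $T_{vv'}$ therefore define a local system $\cV$ of finite rank on $M$. Its space of parallel sections over a simplex $\sigma$ is
$$
   \cV_\sigma=\bigl\{(z_v)_{v\text{ vertex of }\sigma}\;\big|\;z_v\in V,\ z_{v'}=T_{vv'}(z_v)\bigr\},
$$
and restriction to a face is an isomorphism. For the faces $\sigma$ of $\sigma_0$ we identify $\cV_\sigma=V$.

\subsection{A cycle over the fundamental class}

Choose a linear map $z\mapsto\wt z$ from $V$ to the singular $j$-cycles of $\Om^{<a}$ such that $\wt z$ represents $z$. We order the vertices, so that each simplex becomes a singular simplex. Define
$$
   g_0:\sigma_0\times\Om^{<a}\to P^a_{\sigma_0},\qquad g_0(x,\om)=\om\,[q,x].
$$

\begin{proposition}\label{prop:chains}
There exist linear maps
$$
   \Phi_\sigma:\cV_\sigma\to C_{i+j}(P^{a+ir}_\sigma),\qquad i=\dim\sigma,
$$
one for each simplex $\sigma$, such that
\begin{equation}\label{eq:boundary}
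   \partial\Phi_\sigma(z)=\sum_{\tau\text{ facet of }\sigma}\Phi_\tau(z|_\tau)
\end{equation}
and such that $\Phi_\sigma(z)=(g_0)_*(\sigma\times\wt z)$ whenever $\sigma\subset\sigma_0$.
\end{proposition}

\begin{proof}
On $\sigma_0$ and its faces we use the stated formula, which satisfies~\eqref{eq:boundary}. For any vertex $v$ we set $\Phi_v(z)=\wt z\,\alpha_v$. This is a cycle in $P^a_v$, and the two definitions agree on the vertices of $\sigma_0$.

Let $\sigma\not\subset\sigma_0$ have dimension $i\ge1$, and suppose that the maps are defined in lower dimensions. Denote the right hand side of~\eqref{eq:boundary} by $c(z)$. It is a cycle of degree $i+j-1$ in $P^s_\sigma$, where $s=a+(i-1)r$. By~\eqref{eq:budget} we have $a\le s\le b-r$.

If $i\ge2$, the degree of $c(z)$ exceeds $j$, so $c(z)$ bounds in $P^{s+r}_\sigma$ by Lemma~\ref{lem:transport}. If $i=1$, let $v,v'$ be the vertices of $\sigma$ and define $f$ using $v$. Then
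$$
   f_*[c(z)]=T_{vv}(z_v)+T_{v'v}(z_{v'})=z_v+z_v=0,
$$
so $c(z)$ bounds in $P^{s+r}_\sigma$ by the same lemma. In both cases we choose bounding chains for a basis of $\cV_\sigma$ and extend linearly.
\end{proof}

Let $\cV^*$ be the dual local system. Over $\ev^{-1}(\sigma)$ its pullback $\ev^*\cV^*$ is constant with fibre $\cV_\sigma^*$, so $\Phi_\sigma$ is a singular chain with coefficients in $\ev^*\cV^*$. Every $(n-1)$-simplex of $M$ is a facet of exactly two $n$-simplices. Hence~\eqref{eq:boundary} shows that
$$
   Z=\sum_{\dim\sigma=n}\Phi_\sigma\;\in\;C_{n+j}(P^{a+nr};\ev^*\cV^*)
$$
is a cycle.

\subsection{The shriek map}

We detect $Z$ by intersecting it with $\Om\subset P$.

\begin{proof}[Proof of Theorem~\ref{thm:hom-gap}]
Set $s=a+nr$. For $\gamma\in P^s_{\sigma_0}$ with endpoint $x$, the path $\gamma\,[x,q]$ has length less than $s+2\eps\le b$. This gives a map of pairs
$$
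   h:(P^s_{\sigma_0},P^s_{\sigma_0}\setminus\Om)\to(\sigma_0,\sigma_0\setminus\{q\})\times\Om^{<b},\qquad h(\gamma)=(x,\gamma\,[x,q]).
$$
Let $i_!$ be the composition
\begin{align*}
   H_{n+j}(P^s;\ev^*\cV^*)&\longrightarrow H_{n+j}(P^s,P^s\setminus\Om;\ev^*\cV^*)\\
   &\;\cong\; H_{n+j}(P^s_{\sigma_0},P^s_{\sigma_0}\setminus\Om)\otimes V^*\\
   &\stackrel{h_*}{\longrightarrow}H_n(\sigma_0,\sigma_0\setminus\{q\})\otimes H_j(\Om^{<b})\otimes V^*=V\otimes V^*.
\end{align*}
The isomorphism is excision, which applies because $q$ is an interior point of $\sigma_0$.

For $n$-simplices $\sigma\ne\sigma_0$, the chain $\Phi_\sigma$ lies in $P^s\setminus\Om$ and does not contribute to $i_![Z]$. The map $h\circ g_0$ sends $(x,\om)$ to $(x,\om\,[q,x][x,q])$, so it is homotopic over $\sigma_0$ to the inclusion. The formula for $\Phi_{\sigma_0}$ now gives
$$
   i_![Z]=\id_V\ne0.
$$
On the other hand $[Z]=0$ by Lemma~\ref{lem:retract}, because $n+j\ge n$. This contradiction proves the theorem.
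\end{proof}

\section{Examples on spheres}\label{sec:spheres}

We place $n+1$ conical obstacles in $\R^n$ so that they almost fill the space and are separated by thin corridors. The corridors narrow slowly and close up far from the origin. We then shrink the union of the obstacles to a point $q$. Every point is close to $q$, while the balance of momentum forces a geodesic loop at $q$ to touch all $n+1$ obstacles, and hence to cross $n$ corridors.

In this section the indices $i,j,l$ run through $\{0,\dots,n\}$. Let $e_0,\dots,e_n$ be the standard basis of $\R^{n+1}$, and set
$$
   E=\{y\in\R^{n+1}\mid y_0+\dots+y_n=0\},\qquad u_i=e_i-\tfrac1{n+1}(1,\dots,1)\in E.
$$
Fix a smooth, strongly convex, symmetric norm $\|\cdot\|$ on $E$, with dual norm $\|\cdot\|_*$, and define
$$
   R=\max_i\|u_i\|,\qquad m=\max_{i\ne j}\ \max_{\|y\|\le1}\,(y_i-y_j).
$$

\begin{proposition}\label{prop:example}
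For every $\delta>0$ there is a reversible Finsler metric on $S^n=E\cup\{q\}$ with $\rho(q)\le R+\delta$, for which all nonconstant geodesic loops at $q$ and all nonconstant closed geodesics have length at least $2n/m-\delta$. If the norm is Euclidean, the metric is Riemannian.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
The proposition yields every constant $c<2n/(mR)$. The standard Euclidean norm has $m=\sqrt2$ and $R=\sqrt{n/(n+1)}$, which gives (ii). The norm $\max_iy_i-\min_iy_i$ has $m=R=1$. Approximating it by smooth strongly convex symmetric norms gives (i).
\end{proof}

The rest of this section proves Proposition~\ref{prop:example}. The construction has two small parameters. The parameter $\eps$ is chosen first, depending on $n$, $\delta$ and the norm, and the parameter $\eta$ is chosen last.

\subsection{The potential}

For $i\ne j$ consider the linear forms and open sets
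$$
   \ell_{ij}(y)=(1+\eps)y_i-y_j,\qquad O_i=\{y\in E\mid\ell_{ij}(y)>1\text{ for all }j\ne i\}.
$$
The sets $O_i$ are the obstacles. Let $\varphi(x)=0$ for $x\le1$. For $x>1$ let $\varphi(x)$ be the constant multiple of $\exp\bigl(x-\frac1{x-1}\bigr)$ with $\varphi(1+\eps)=1$. Then $\varphi$ is smooth and $\varphi'\ge\varphi\ge0$. Define
$$
   U=\sum_i\prod_{j\ne i}\varphi\circ\ell_{ij}\,:\,E\to[0,\infty).
$$
It is positive exactly on the union of the obstacles.

\begin{lemma}\label{lem:potential}
(a) For all $y\in E$ we have $dU_y(y)\ge U(y)$.

(b) There is $c_0>0$ such that $-dU(u_l)\ge c_0\|dU\|_*$ on $E\setminus O_l$, for every $l$.

(c) The function $U$ is proper. If $y_i$ is a largest coordinate of $y$, then $U(y+(1+\eps)u_i)\ge1$.
\end{lemma}

\begin{proof}
We have $dU=\sum_{i\ne j}\kappa_{ij}\ell_{ij}$, where
$$
   \kappa_{ij}=(\varphi'\circ\ell_{ij})\prod_{l\ne i,j}\varphi\circ\ell_{il}.
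$$
The function $\kappa_{ij}$ is nonnegative and vanishes outside $O_i$. Since $\varphi'\ge\varphi$, the sum $\kappa=\sum\kappa_{ij}$ satisfies $\kappa\ge U$. As $\ell_{ij}>1$ on $O_i$, we obtain $dU_y(y)\ge\kappa(y)\ge U(y)$. This is (a).

Outside $O_l$ only the terms with $i\ne l$ occur, and for these
$$
   -\ell_{ij}(u_l)=\frac{\eps}{n+1}+\delta_{jl}\ge\frac{\eps}{n+1},
$$
with $\delta_{jl}$ the Kronecker symbol. Thus $-dU(u_l)\ge\eps\kappa/(n+1)$ there. Together with $\|dU\|_*\le\kappa\max\|\ell_{ij}\|_*$ this gives (b).

If $y_i$ is a largest coordinate, then $\ell_{ij}(y)\ge\eps y_i\ge0$ for all $j\ne i$. Hence $U(y)\ge\varphi(\eps y_i)^n$, which tends to infinity with $y$. Since $\ell_{ij}(u_i)\ge1$, we also have $\ell_{ij}(y+(1+\eps)u_i)\ge1+\eps$ for all $j\ne i$. This proves (c).
\end{proof}

\subsection{The metric}

By Lemma~\ref{lem:potential}(a), $U$ has positive radial derivative wherever it is positive. Let $|\cdot|$ be the Euclidean norm. Choose a smooth nondecreasing function $\chi$ of $|y|$ which vanishes on a ball containing $\{U\le2\}$ and equals $1$ outside a larger ball. For a sufficiently large constant $C$, the function
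$$
   W=(1-\chi)U+\chi\cdot(C-|y|^{-2})
$$
again has positive radial derivative wherever it is positive. It agrees with $U$ on $\{U\le2\}$, exceeds $2$ elsewhere, and extends smoothly to $S^n$. Its only critical point in $\{W>0\}$ is a nondegenerate maximum at $q$.

Let $F_1$ be a reversible Finsler metric on $S^n$ which equals $\|\cdot\|$ on $\{U\le2\}$, and which is Riemannian if the norm is Euclidean. It is obtained by interpolating between $\|\cdot\|^2$ and the square of the round metric. Our metric will have the form
$$
   F=\mu F_1,\qquad\mu=e^{-\psi\circ W},
$$
for a smooth increasing function $\psi$. Let $H(x,\xi)$ be the dual norm of $F_1$. The geodesics of $F$, parametrized by $F_1$-arclength, are the projections of the solutions of
\begin{equation}\label{eq:hamilton}
   \dot x=\partial_\xi H,\qquad\dot\xi=-\partial_xH+d\mu,\qquad H(x,\xi)=\mu(x).
\end{equation}

\begin{lemma}\label{lem:convex}
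There is a constant $K\ge1$, independent of $\psi$, with the following property. If $\gamma$ is a nonconstant $F$-geodesic, then every critical point of $W\circ\gamma$ at which $W\ge1/2$ and $\psi'(W)\ge K$ is a strict local maximum.
\end{lemma}

\begin{proof}
Let $\gamma_1$ be the $F_1$-geodesic with the same velocity as $\gamma$ at the point in question. From~\eqref{eq:hamilton} and the homogeneity of $H$ we get, at this point,
$$
   (W\circ\gamma)''=(W\circ\gamma_1)''-\psi'(W)\,Q(dW,dW),
$$
where $Q=\partial_\xi^2H$ is evaluated at the unit covector $\xi/\mu$. The form $Q$ is positive semidefinite with kernel $\R\xi$. It is therefore positive definite on the annihilator of $\dot\gamma$, which contains $dW$. (In the Riemannian case the last factor is simply $|dW|^2$.)

In a neighbourhood of $q$ the first term is negative, because $q$ is a nondegenerate maximum. On the rest of the compact set $\{W\ge1/2\}$ the first term is bounded, and $Q(dW,dW)$ is bounded below by a positive constant. So $(W\circ\gamma)''<0$ if $K$ is large.
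\end{proof}

Set $\eta_0=1/(2K)$ and let $0<\eta<\eta_0$. Choose $\psi$ with
$$
   \psi(w)=-\tfrac12\log(1-w)\quad\text{for }w\le1-\eta,\qquad\psi'(w)\ge K\quad\text{for }w\ge1-\eta_0.
$$
These conditions are compatible by the choice of $\eta_0$. This completes the definition of $F$. On the compact set
$$
   D=\{W\le1-\eta\}=\{U\le1-\eta\}\subset E
$$
we have $F=\mu\|\cdot\|$ with $\mu=\sqrt{1-U}$, and outside $D$ we have $\mu\le\sqrt\eta$.

By Lemma~\ref{lem:potential}(c), every point of $D$ is joined to $\partial D$ by a segment of $F$-length at most $(1+\eps)R$. Every point outside the interior of $D$ is joined to $q$ by a radial ray on which $\mu\le\sqrt\eta$, and these rays have uniformly bounded $F_1$-length. Hence
$$
   \rho(q)\le R+\delta
$$
if $\eps$ and then $\eta$ are sufficiently small.

\subsection{The geodesics}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $\gamma$ be a nonconstant geodesic loop at $q$, or a nonconstant closed geodesic. We may assume that its length is at most $2n/m$. The minimum of $W\circ\gamma$ is attained at a critical point, since $q$ is the unique maximum of $W$. By Lemma~\ref{lem:convex} this minimum is less than $1-\eta_0$.

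Let $y:[0,T]\to D$ be the maximal arc of $\gamma$ in $D$ through a minimum point, parametrized so that $\|\dot y\|=1$. Either $y$ is a closed geodesic, or both of its endpoints lie on $\partial D$. In $D$ the equations~\eqref{eq:hamilton} give
$$
   \|\xi\|_*=\xi(\dot y)=\mu,\qquad\dot\xi=-\frac{dU}{2\mu}.
$$
So $\|\xi\|_*>\sqrt{\eta_0}$ at the minimum point, and $\|\xi\|_*=\sqrt\eta$ on $\partial D$. The $F$-length of $y$ is $\int_0^T\mu\,ds\le2n/m$.

\emph{Step 1: The arc meets every obstacle.} Suppose that it misses $O_l$. By Lemma~\ref{lem:potential}(b) we have $\dot\xi(u_l)\ge c_0\|\dot\xi\|_*$, hence
$$
   \xi(u_l)\Big|_0^T\ge c_0\int_0^T\|\dot\xi\|_*\,ds.
$$
If $y$ is a closed geodesic, the left hand side vanishes. Then $\xi$ is constant and $y$ is a straight line, which is absurd. Otherwise we obtain $2R\sqrt\eta\ge c_0(\sqrt{\eta_0}-\sqrt\eta)$. This is false for small $\eta$, because $c_0$ and $\eta_0$ do not depend on $\eta$.

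\emph{Step 2: The arc stays in a region independent of $\eps$.} By Lemma~\ref{lem:potential}(a) and $U=1-\mu^2$,
$$
   \frac{d}{ds}\,\xi(y)=\mu-\frac{dU_y(y)}{2\mu}\le\mu-\frac{1-\mu^2}{2\mu}\le\frac{3\mu-1}2.
$$
The boundary term $\xi(y)\big|_0^T$ vanishes for a closed geodesic. Otherwise its absolute value is at most $2\sqrt\eta\,\max_{\{U\le1\}}\|y\|$, which is less than $1/2$ for small $\eta$. Integration therefore gives
$$
   T\le T_0:=6n/m+1.
$$
On $E$ the coordinate $y_i$ is the average of the differences $y_i-y_j$, so it varies by at most $mT_0$ along the arc. Summing the inequalities that define $O_i$ shows that $y_i>0$ on $O_i$. By Step 1, every coordinate is thus at least $-mT_0$ along the whole arc. Since the coordinates add up to zero, each of them is also at most $nmT_0$.

\emph{Step 3: The arc crosses $n$ corridors.} Set $\theta=1-\eps nmT_0$, which is positive for small $\eps$. By Step 2, at each point of the arc in $\ol{O_i}$ we have $y_i-y_j\ge\theta$ for all $j\ne i$. Consequently the nonempty compact sets
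$$
   I_i=\{s\in[0,T]\mid y(s)\in\ol{O_i}\},\qquad i=0,\dots,n,
$$
have mutual distance at least $2\theta/m$. The complement of their union contains at least $n$ disjoint open intervals whose two endpoints lie in different sets $I_i$. On these intervals $U=0$ and $\mu=1$. So the length of $\gamma$ is at least $2n\theta/m$. As $T_0$ does not depend on $\eps$, this exceeds $2n/m-\delta$ for small $\eps$.
\end{proof}

\appendix

\section{Length and energy}\label{app:energy}

\begin{proof}[Proof of Lemma~\ref{lem:morse}]
The set $\cS(A,q)$ is closed because the unit vectors orthogonal to $A$ form a compact set.

Let $\cE(\gamma)\ge L(\gamma)$ be the $L^2$-norm of the speed of $\gamma$. For the sublevel sets of $\cE$ on $\Om$, the assertion is classical Morse theory with broken geodesics, as in~\cite[\S16]{Milnor}. The critical points are the geodesics orthogonal to $A$, and $\cE=L$ on them. Below a regular value, the finite dimensional model is the interior of a compact manifold with boundary. In the Finsler case the energy on this model is of class $C^1$, which is all that is needed here.

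It remains to see that the inclusion $\{\cE<s\}\subset\{L<s\}$ is a weak homotopy equivalence. Consider a compact family in $\{L<s\}$, together with a closed subfamily in $\{\cE<s\}$. For large $N$, deform each path into the broken geodesic through its points at the times $i/N$. This increases neither $L$ nor $\cE$.

Let $l_1,\dots,l_N$ be the lengths of the pieces, so that now $L=\sum l_i$. If the $i$-th piece is traversed in time $\tau_i$, then $\cE^2=\sum l_i^2/\tau_i$, which is a convex function of $\tau$. Move $\tau$ linearly from $\tau_i=1/N$ to $\tau_i=(l_i+\delta)/(L+N\delta)$. The length does not change, and at the end $\cE^2\le L(L+N\delta)$. For small $\delta>0$ this is less than $s^2$ on the whole family. By convexity, the subfamily stays in $\{\cE<s\}$ throughout.
\end{proof}

\end{document}
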